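\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm, amsmath, amssymb, mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ku}{\mathcal{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Trace formula and functional equation for $\GL(n)$, and a converse}
\author{Claude}
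\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the trace formula proof of the functional equation of the standard $L$-function from $\GL(2)$ to all cusp forms on $\GL(n)$ over a number field. The two Kuznetsov formulae involved are matched, across all Bruhat cells, by Poisson summation in one modulus at a time. We also prove a converse: up to a scalar, the Kuznetsov formula is the only Whittaker-equivariant distribution with rational moduli that satisfies such a functional equation.
\end{abstract}

\subjclass[2020]{11F66, 11F72, 11L05, 11F70}
\keywords{Beyond endoscopy, $L$-function, functional equation, Voronoi formula, Kloosterman integral, Kuznetsov trace formula, converse theorem}

\maketitle

\section{Introduction}

The functional equation of an $L$-function amounts to a summation formula for its coefficients. Averaged over a family by a trace formula, it becomes an identity between sums of Kloosterman sums, in which no automorphic form is visible. This raises two questions. Can the identity be proved directly on the geometric side? And how much of the trace formula does it remember?

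\subsection{Beyond Endoscopy}
The first question belongs to the program of Langlands \cite{Lan}, in the form given to it by Venkatesh \cite{Ven} and Sakellaridis \cite{Sak1, Sak2}. Revisiting work of Herman \cite{Her}, Kwan and Leung \cite{KL} used the Petersson formula to prove an averaged Voronoi formula, and from it the functional equation, for holomorphic cusp forms of weight $k\ge 4$. Their nebentypus is either primitive, or trivial with square-free level. Li \cite{Li} gave an adelic treatment for $\GL(2)$.

In this article we answer both questions for the standard $L$-function of $\GL(n)$, for every $n$, over every number field, and with arbitrary ramification. The new difficulty is that the Kuznetsov formula now has $2^{n-1}$ Bruhat cells, and the functional equation mixes them.

\subsection{Set-up}
Let $F$ be a number field with ring of adeles $\A$, and let $\psi$ be a non-trivial character of $\A/F$. Vector spaces and unipotent groups over $\A$ carry their Tamagawa measures. Let $M_n$ be the space of $n\times n$ matrices, $N_n$ the upper unipotent group, and $w_n$ the antidiagonal permutation matrix. Put $\theta(u):=\psi(u_{1,2}+\dots+u_{n-1,n})$ for $u\in N_n(\A)$. The group $N_n\times N_n$ acts on $M_n$ by $x\mapsto u^txv$. The upper left $i\times i$ minors $\Delta_i(x)$, $1\le i\le n$, are invariant, and we call them the \emph{moduli}. We set $\Delta_0:=1$.

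A \emph{block} is a matrix $[a]_m:=aw_m$ with $a\in F^\times$ and $m\ge1$. A \emph{word} $\alpha=[a_1]_{m_1}\cdots[a_r]_{m_r}$ is a possibly empty sequence of blocks. We identify it with the block diagonal matrix of size $|\alpha|:=m_1+\dots+m_r$. For a Schwartz--Bruhat function $\Phi\in\Sc(M_n(\A))$ and $|\alpha|=i\le n$, the \emph{partial Kloosterman integral} is
\begin{align}\label{defL}
\sL_\alpha\Phi(D) \ := \ \int \Phi\big(u^t\diag(\alpha,D)\,v\big)\,\theta(uv)\,du\,dv \qquad (D\in M_{n-i}(\A)).
\end{align}
Here $u,v$ run over the elements of $N_n(\A)$ whose lower right block of size $n-i$ is the identity, modulo the stabilizer of $\alpha$ in $N_i(\A)^2$. When $i=n$ this is a number, the adelic form of a Kloosterman sum times its archimedean weight. We put
\begin{align}\label{defK}
\Ku_\psi(\Phi) \ := \ \sum_{|\alpha|=n}\sL_\alpha\Phi \ + \sum_{|\alpha|=n-1}\sL_\alpha\Phi(0).
\end{align}
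The first sum is the geometric side of the Kuznetsov formula, and the second is a boundary term coming from singular matrices. At almost all places $\Phi$ is the characteristic function of the integral matrices, which inserts the Dirichlet coefficients of the standard $L$-function on the spectral side. The dual test function is
\begin{align}\label{defFT}
\Phi^\vee(x) \ := \ \int_{M_n(\A)}\Phi(y)\,\psi\big(\tr(yw_nxw_n)\big)\,dy .
\end{align}
A bar over an operator means that $\psi$ is replaced by $\overline\psi$. For $|\alpha|+|\beta|=n$ we define the \emph{mixed Kloosterman integral}
\begin{align*}
K(\alpha\mid\beta) \ := \ \overline{\sL}_\beta\big((\sL_\alpha\Phi)^\vee\big).
\end{align*}
Thus $K(\alpha\mid\varnothing)$ is a Kloosterman integral of $\Phi$, and $K(\varnothing\mid\beta)$ is one of $\Phi^\vee$.

\subsection{Main results}

\subsubsection{The summation formula}
We begin with the geometric form of the averaged Voronoi formula. It is obtained by adding up Poisson formulae in a single variable.

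\begin{thm}\label{sumthm}
Let $n\ge1$ and $\Phi\in\Sc(M_n(\A))$. For words with $|\alpha|+|\beta|=n-1$, define $f=f_{\alpha,\beta}\in\Sc(\A)$ by $f^\vee=\overline{\sL}_\beta((\sL_\alpha\Phi)^\vee)$.
\begin{enumerate}
\item\label{termwise} For $c\in F^\times$ we have $f(c)=K(\alpha[c]_1\mid\beta)$ and $f^\vee(c)=K(\alpha\mid\beta[c]_1)$. Moreover,
\begin{align*}
f(0)&=\begin{cases}K(\alpha[1/b]_{m+1}\mid\beta') & \text{if }\beta=\beta'[b]_m,\\ \sL_\alpha\Phi(0)&\text{if }\beta=\varnothing,\end{cases}\\
f^\vee(0)&=\begin{cases}K(\alpha'\mid\beta[1/a]_{l+1}) & \text{if }\alpha=\alpha'[a]_l,\\ \overline{\sL}_\beta\Phi^\vee(0)&\text{if }\alpha=\varnothing.\end{cases}
\end{align*}
\item\label{total} The sum over all $(\alpha,\beta)$ of the identities $\sum_{c\in F}f_{\alpha,\beta}(c)=\sum_{c\in F}f^\vee_{\alpha,\beta}(c)$ converges absolutely. Every mixed integral with two non-empty words occurs exactly once on each side. After these are cancelled, there remains
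\begin{align}\label{PSF}
\Ku_\psi(\Phi) \ = \ \Ku_{\overline\psi}(\Phi^\vee).
\end{align}
\end{enumerate}
\end{thm}

\subsubsection{The functional equation}
Let $n\ge2$, and let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A)$ whose central character is trivial on $\R_{>0}$. Let $S$ be a finite set of places, containing the archimedean ones, outside of which $\pi$ and $\psi$ are unramified. For an ideal $\fm$ prime to $S$, let $\mathrm{N}\fm^{(n-1)/2}\lambda_\pi(\fm)$ be the eigenvalue of the Hecke operator given by the integral matrices of determinant $\fm$. Put $L^S(s,\pi):=\sum_\fm\lambda_\pi(\fm)\,\mathrm{N}\fm^{-s}$ for large $\re s$. From Thm.~\ref{sumthm} we deduce the following theorem of Godement and Jacquet \cite{GJ}.

\begin{thm}\label{FEthm}
The function $L^S(s,\pi)$ has an entire continuation, and
\begin{align}\label{FE}
L^S(s,\pi) \ = \ \prod_{\nu\in S}\gamma(s,\pi_\nu,\psi_\nu)\cdot L^S(1-s,\widetilde\pi).
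\end{align}
The completed $L$-function is entire and bounded in vertical strips.
\end{thm}

For $n=2$ and $F=\Q$ this covers Maass forms, and holomorphic newforms of every weight $k\ge1$, level and nebentypus. We recover the root numbers of \cite{KL} in Sect.~\ref{classical}.

\subsubsection{The converse}
A \emph{Kloosterman distribution} is a tempered distribution $T$ on $M_n(\A)$ such that
\begin{align*}
T\big(\Phi(u^t\,\cdot\,v)\big) \ = \ \overline\theta(uv)\,T(\Phi) \qquad (u,v\in N_n(\A)).
\end{align*}
Its \emph{dual} $T'$ is defined by $T'(\Phi^\vee)=T(\Phi)$, and is a Kloosterman distribution for $\overline\psi$. We say that a polynomial $Q$ is \emph{rational on $T$} if $T$ is invariant under multiplication by $\psi(cQ)$ for every $c\in F$. Informally, $T$ lives on the set where $Q$ takes values in $F$.

\begin{thm}\label{convthm}
Let $n\ge1$, and let $T$ be a Kloosterman distribution on which $\Delta_1,\dots,\Delta_n$ are rational. Then the determinant is rational on $T'$ if and only if $T$ is a constant multiple of $\Ku_\psi$.
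\end{thm}

\subsection{Sketch of argument}

\subsubsection{Local ingredients}
The operator $\sL_\alpha$ removes rows and columns from the upper left corner of a matrix. Its conjugate $\sR_\beta$ under the Fourier transform removes them from the lower right corner. Thm.~\ref{sumthm} rests on two relations:
\begin{align}\label{tworel}
\sL_\alpha\sR_\beta=\sR_\beta\sL_\alpha \qquad\text{and}\qquad \sR_{[b]_{n-1}}\Phi(0)=\sL_{[1/b]_n}\Phi .
\end{align}
The first holds up to a phase which is trivial at rational points, and it plays the role of additive reciprocity. The second identifies a zero frequency of one Bruhat cell with a term of another. For $n=2$ it corresponds to the observation in \cite[Sect.~3.3]{KL} that the diagonal term supplies the missing modulus $c=0$. For larger $n$, a block of size $m+1$ is absorbed by a Poisson summation which lies $m$ steps further along the chain.

\subsubsection{Global ingredients}
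On the geometric side we use the product formula and Poisson summation for $F\subset\A$. On the spectral side we use the rapid decay of cusp forms and their Fourier expansion. For the converse, we let the moduli of $T$ and of $T'$ act on test functions. Their commutators lead to an induction on $n$, which is completed by an uncertainty principle at one finite place.

\subsubsection{Trace formula}
We use the Kuznetsov formula as a formula for the Whittaker coefficients of an automorphic kernel. These coefficients determine the cuspidal part of the kernel (Lem.~\ref{isolate}), so the continuous spectrum need not be expanded.

\subsection{Comments on the assumptions}
Thm.~\ref{sumthm} imposes no local condition on $\Phi$. In Thm.~\ref{convthm}, the determinant is the variable which indexes the Dirichlet coefficients. So the hypothesis on $T'$ asks only that the dual side be a Dirichlet series, and nothing is assumed about its other moduli. The theorem applies, for instance, when arbitrary bounded weights are inserted in (\ref{defK}). Neither condition on the determinant can be dropped. A single Kloosterman integral satisfies every condition except the one on $T'$. The part of $\Ku_{\overline\psi}(\Phi^\vee)$ with first modulus $1$ satisfies every condition except the rationality of $\Delta_n$ on $T$.

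We treat only the standard $L$-function of $\GL(n)$, and obtain no new case of the functional equation.

\subsection{Related works}
The closest predecessor is the paper of Li \cite{Li}, who gives a direct proof of the summation formula for $n=2$ and relates it to the functional equation. Twists by Dirichlet characters in level one are treated in \cite{KL2}, and the symmetric square in level one by Deng and Wu \cite{DW}.

The local theory behind (\ref{tworel}) is due to Jacquet. He used partial Kloosterman integrals and Weil's formula to express the Kloosterman integrals of $\Phi^\vee$ by those of $\Phi$ \cite{Jac1}, and the local form of the second relation goes back to \cite{Jac2}. Aizenbud and Gourevitch \cite{AG} treated the archimedean case. We prove adelically what we need of this theory. Sakellaridis \cite{Sak1, Sak2} interpreted Jacquet's formula as a Hankel transform, and proposed that such transforms should lead to global summation formulae for the trace formula. Thm.~\ref{sumthm} carries this out in all ranks.

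The final identity (\ref{PSF}) can also be read off from Poisson summation on $M_n$, which is the starting point of \cite{GJ}. We do not use that formula, and what is new in Thm.~\ref{sumthm} is the comparison term by term. Once a single $\pi$ has been isolated, the last step (Sect.~\ref{mellin}) is the same as in \cite{GJ}, from which we also take the local factors.

For $n=1$, Thm.~\ref{convthm} is the familiar characterization of the Dirac comb. We know of no earlier result of this kind for any $n\ge2$. The converse theorems in \cite{Ven, BFL, BL} are of a different nature: they use a trace formula to recognize the coefficients of a single form.

\section{Preliminaries}

\subsection{Test functions and distributions}
A function on $\A^r$ is \emph{rapidly decreasing} if it has compact support in the finite adelic variable and is $O_j((1+|x_\infty|)^{-j})$ for every $j$. A tempered distribution is a linear form on $\Sc(\A^r)$ which is continuous in the archimedean factor. We use the following standard fact.
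\begin{itemize}
\item[($*$)] A tempered distribution on $\A^r\times\A^s$ which transforms by a unitary character under the translations of $\A^s$ factors through integration over $\A^s$ against the inverse character. The same holds over a local field.
\end{itemize}
The inverse of (\ref{defFT}) is the same transform for $\overline\psi$. In computations we prefer
\begin{align*}
\widehat\Phi(x) \ := \ \Phi^\vee(w_nxw_n) \ = \ \int\Phi(y)\,\psi(\tr(yx))\,dy .
\end{align*}

\subsection{Kloosterman integrals}
An orbit of $N_n\times N_n$ is \emph{relevant} if $\sum_i(u_{i,i+1}+v_{i,i+1})$ vanishes on the stabilizers of its points.

\begin{lemma}\label{relevant}
The relevant orbits in $M_n(F)$ are represented, without repetition, by the words of size $n$ and the matrices $\diag(\alpha,0)$ with $|\alpha|=n-1$. The same holds over a completion of $F$.
\end{lemma}

\begin{proof}
For invertible matrices this is well known; see \cite[Sect.~2]{Jac1}. By elimination, every orbit contains a matrix $\gamma$ with at most one non-zero entry in each row and column. If column $j<n$ of $\gamma$ is zero, then adding a multiple of it to column $j+1$ fixes $\gamma$, so $\gamma$ is not relevant. The same applies to rows. Hence a singular relevant $\gamma$ has the form $\diag(\gamma',0)$ with $\gamma'$ invertible. Such a matrix has the same stabilizer as $\gamma'$.
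\end{proof}

For $A\in\GL_i(\A)$ and $D\in M_{n-i}(\A)$, write
\begin{align*}
\bfm(A,D;X,Y):=\begin{pmatrix}1&0\\Y&1\end{pmatrix}\begin{pmatrix}A&0\\0&D\end{pmatrix}\begin{pmatrix}1&X\\0&1\end{pmatrix}=\begin{pmatrix}A&AX\\YA&D+YAX\end{pmatrix}
\end{align*}
and
\begin{align*}
\sE_A\Phi(D) \ := \ \iint\Phi\big(\bfm(A,D;X,Y)\big)\,\psi(X_{i,1}+Y_{1,i})\,dX\,dY .
\end{align*}
For $i=n$ we read this as $\Phi(A)$. The map $\bfm$ is injective, so the stabilizer of $\diag(A,D)$ is the product of the stabilizers of $A$ and $D$. The stabilizer of $aw_l$ is given by $v^{-1}=w_lu^tw_l$, and $1\times N_l$ is a complement to it. Integration in stages in (\ref{defL}) therefore gives
\begin{align}\label{stages}
\sL_\alpha\Phi=\int\sE_{u^t\alpha v}\Phi\ \theta(uv)\,du\,dv,\qquad
\sL_{[a]_l}\Phi=\int_{N_l(\A)}\sE_{aw_lv}\Phi\ \theta(v)\,dv,\qquad
\sL_{\alpha\alpha'}=\sL_{\alpha'}\sL_\alpha ,
\end{align}
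where the first integral is over $N_{|\alpha|}(\A)^2$ modulo the stabilizer. In the same way, for $l<i$ and $A'\in\GL_{i-l}(\A)$,
\begin{align}\label{stages2}
\sE_{A'}\sL_{[a]_l}\Phi \ = \ \iiint\sE_{\bfm(aw_lv,A';X,Y)}\Phi\ \theta(v)\,\psi(X_{l,1}+Y_{1,l})\,dX\,dY\,dv .
\end{align}
Indeed, both sides integrate over $v$ and over two copies of the unipotent radical of type $(l,i-l,n-i)$, against $\theta$.

The map $(v,D,X,Y)\mapsto\bfm(aw_lv,D;X,Y)$ is a polynomial isomorphism over $F$ onto an affine subspace of $M_n$. So all these integrals converge absolutely, and $\sL_\alpha$ maps $\Sc(M_n(\A))$ to $\Sc(M_{n-|\alpha|}(\A))$.

\subsection{Summation formulae}
The Poisson formula states that $\sum_{c\in F}f(c)=\sum_{c\in F}f^\vee(c)$ for $f\in\Sc(\A)$. For a unipotent group $V$, write $[V]:=V(F)\backslash V(\A)$.

\begin{lemma}[Kuznetsov formula, geometric side]\label{kuz}
The sums in (\ref{defK}) converge absolutely and define a Kloosterman distribution. We have
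\begin{align*}
\Ku_\psi(\Phi)&=\iint_{[N_n]^2}\ \sum_{\gamma}\Phi(u^t\gamma v)\,\theta(uv)\,du\,dv,\\
\Ku_{\overline\psi}(\Phi^\vee)&=\iint_{[N_n]^2}\ \sum_{\gamma}\widehat\Phi(v^{-1}\gamma u^{-t})\,\theta(uv)\,du\,dv,
\end{align*}
where $\gamma$ runs over the matrices in $M_n(F)$ of rank at least $n-1$.
\end{lemma}

\begin{proof}
The function $\sum_\gamma|\Phi(u^t\gamma v)|$ is bounded on the compact set $[N_n]^2$, so we may unfold orbit by orbit. The integral of $\theta(uv)$ over the adelic quotient of a stabilizer is $1$ for a relevant orbit and $0$ otherwise. Now Lem.~\ref{relevant} gives the first formula. The second follows from the first by conjugating with $w_n$.
\end{proof}

\section{Proof of Theorem \ref{sumthm}}

Define $\sR_\beta$ by $(\sR_\beta\Phi)^\vee=\overline{\sL}_\beta\Phi^\vee$. Then $\sR_{\beta\beta'}=\sR_{\beta'}\sR_\beta$. Both $K(\alpha\mid\beta)$ and $f_{\alpha,\beta}$ are given by $\sR_\beta\sL_\alpha\Phi$, according as $|\alpha|+|\beta|$ is $n$ or $n-1$.

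In Steps 1--4, let $\beta=[b]_m$ be a single block, with $i:=n-m\ge1$. Let $\bfe$ be the $m\times i$ matrix with a $1$ in position $(1,i)$ and zeros elsewhere. For $A\in M_i(\A)$ and $B\in M_m(\A)$, put
\begin{align*}
\Phi_{A,B}(X,Y) \ := \ \int_{M_m(\A)}\Phi\begin{pmatrix}A&X\\Y&D\end{pmatrix}\psi(\tr(DB))\,dD .
\end{align*}
This is a Schwartz--Bruhat function of $(A,B,X,Y)$.

\subsection{Step 1: Fourier inversion}
For $\phi\in\Sc(M_m(\A))$, the definition of $\sR_\beta$ reads
\begin{align}\label{Rterminal}
\sR_\beta\phi \ = \ \int_{N_m(\A)}\widehat\phi(v^{-1}\beta)\,\theta(v)\,dv .
\end{align}
For $\Phi\in\Sc(M_n(\A))$, we use the second formula in (\ref{stages}), conjugate by $w_n$, and invert the unipotent variables. This gives
\begin{align*}
\widehat{\sR_\beta\Phi}(C)=\int_{N_m(\A)}\theta(v)\iint\widehat\Phi\begin{pmatrix}C+XBY&-XB\\-BY&B\end{pmatrix}\psi(X_{i,1}+Y_{1,i})\,dX\,dY\,dv,
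\qquad B:=v^{-1}\beta .
\end{align*}
Multiply by $\psi(-\tr(AC))$ and integrate over $C$; the resulting integral converges absolutely. Substitute $P=-XB$, $Q=-BY$ and $C'=C+PB^{-1}Q$. The Jacobian is $1$ by the product formula, and the inner integrand becomes
\begin{align*}
\widehat\Phi\begin{pmatrix}C'&P\\Q&B\end{pmatrix}\psi\Big(-\tr(AC')-\tr\big((\bfe^t-AP)B^{-1}Q\big)-\tr(B^{-1}\bfe P)\Big).
\end{align*}
Fourier inversion in $(C',Q)$ now shows that, for every $A\in M_i(\A)$,
\begin{align}\label{Rformula}
\sR_\beta\Phi(A) \ = \ \int_{N_m(\A)}\Psi(A,v^{-1}\beta)\,\theta(v)\,dv,
\end{align}
where
\begin{align}\label{Psi}
\Psi(A,B):=\int\bigg(\int\Phi_{A,B}\big((\bfe^t-AP)B^{-1},Y\big)\,\psi\Big(\tr\big((Y-B^{-1}\bfe)P\big)\Big)\,dY\bigg)dP .
\end{align}

\subsection{Step 2: Reciprocity}
Suppose that $A$ is invertible. In (\ref{Psi}) put $P=A^{-1}(\bfe^t-XB)$, so that $dP=|\det A|^{-m}dX$. The phase is then $q(X,Y)-(A^{-1})_{i,i}(B^{-1})_{1,1}$, where
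\begin{align*}
q(X,Y) \ := \ (A^{-1}X)_{i,1}+(YA^{-1})_{1,i}-\tr(YA^{-1}XB).
\end{align*}
On the other hand, taking the entries of $\bfm(A,D;X,Y)$ as variables gives, for every $B$,
\begin{align}\label{Ehat}
\widehat{\sE_A\Phi}(B) \ = \ |\det A|^{-2m}\iint\Phi_{A,B}(X,Y)\,\psi(q(X,Y))\,dX\,dY .
\end{align}
For $B=v^{-1}\beta$, the entry $\kappa:=(B^{-1})_{1,1}$ equals $1/b$ if $m=1$ and $0$ otherwise. In particular it lies in $F$ and does not depend on $v$. Combining (\ref{Rterminal})--(\ref{Ehat}), we obtain
\begin{align}\label{recip}
\sR_\beta\Phi(A) \ = \ |\det A|^m\,\psi\big(-\kappa\,(A^{-1})_{i,i}\big)\,\sR_\beta(\sE_A\Phi)\qquad(A\in\GL_i(\A)).
\end{align}
We also record from (\ref{Ehat}) that
\begin{align}\label{major}
|\widehat{\sE_A\Phi}(B)| \ \le \ |\det A|^{-2m}\mathcal{M}(A,B),\qquad \mathcal{M}(A,B):=\iint|\Phi_{A,B}(X,Y)|\,dX\,dY,
\end{align}
and that $\mathcal{M}$ is rapidly decreasing on $M_i(\A)\times M_m(\A)$.

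\subsection{Step 3: Commutation}
\begin{lemma}\label{commute}
For all words with $|\alpha|+|\beta|\le n$, we have $\sL_\alpha\sR_\beta\Phi=\sR_\beta\sL_\alpha\Phi$.
\end{lemma}

\begin{proof}
It is enough to treat blocks $\alpha=[a]_l$ and $\beta=[b]_m$, so that $l\le i$. The bound (\ref{major}) allows us to exchange $\sR_\beta$ with the integrals below.

Suppose $l=i$. For $A=aw_lv$ we have $|\det A|=1$ and $(A^{-1})_{i,i}=(\alpha^{-1})_{i,i}\in F$. So (\ref{recip}) reads $\sR_\beta\Phi(A)=\sR_\beta(\sE_A\Phi)$. Integrate this against $\theta(v)$ and use (\ref{stages}).

Suppose $l<i$, and let $A'\in\GL_{i-l}(\A)$. For $A=\bfm(aw_lv,A';X,Y)$ we have $|\det A|=|\det A'|$, and the lower right block of $A^{-1}$ is $A'^{-1}$. Integrate (\ref{recip}) against $\theta(v)\psi(X_{l,1}+Y_{1,l})$. By (\ref{stages2}),
\begin{align*}
\sL_\alpha\sR_\beta\Phi(A') \ = \ |\det A'|^m\,\psi\big(-\kappa\,(A'^{-1})_{i-l,i-l}\big)\,\sR_\beta(\sE_{A'}\sL_\alpha\Phi).
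\end{align*}
The right side is $\sR_\beta\sL_\alpha\Phi(A')$, by (\ref{recip}) applied to $\sL_\alpha\Phi$. Both functions are continuous, and $\GL_{i-l}(\A)$ is dense in $M_{i-l}(\A)$.
\end{proof}

\subsection{Step 4: The zero frequency}
\begin{lemma}\label{zero}
If $n=m+1$, then $\sR_{[b]_m}\Phi(0)=\sL_{[1/b]_{m+1}}\Phi$.
\end{lemma}

\begin{proof}
Here $i=1$, and $\bfe$ is the first standard column vector $e_1$. Fourier inversion in (\ref{Psi}) gives $\Psi(0,B)=\Phi_{0,B}(e_1^tB^{-1},B^{-1}e_1)$. Put $z:=1/b$. For $B^{-1}=zw_mv$ we have $e_1^tB^{-1}=ze_m^t$ and $B^{-1}e_1=ze_m$. The substitution $D=zw_mH$ then gives $\Psi(0,v^{-1}\beta)=\widehat g(v^{-1})$, where
\begin{align*}
g(H):=\Phi\begin{pmatrix}0&ze_m^t\\ ze_m&zw_mH\end{pmatrix}=\Phi(zw_{m+1}v_H),\qquad v_H:=\begin{pmatrix}e_1&H\\0&e_m^t\end{pmatrix}.
\end{align*}
By (\ref{Rformula}), $\sR_\beta\Phi(0)=\int_{N_m(\A)}\widehat g(v)\overline\theta(v)\,dv$. Now
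\begin{align*}
\tr(Hv)-\sum_jv_{j,j+1} \ = \ \tr H+\sum_{j<k}(H_{k,j}-\delta_{k,j+1})\,v_{j,k}.
\end{align*}
By Fourier inversion in the entries $v_{j,k}$, we get $\sR_\beta\Phi(0)=\int g(H)\psi(\tr H)\,dH$. Here $H$ runs over the matrices with $1$ on the subdiagonal and $0$ below it. On this set $H\mapsto v_H$ is a measure preserving bijection onto $N_{m+1}(\A)$, and $\psi(\tr H)=\theta(v_H)$.
\end{proof}

\subsection{Step 5: Absolute convergence}
We claim that
\begin{align}\label{absconv}
\sum_{|\alpha|+|\beta|=n}|K(\alpha\mid\beta)| \ < \ \infty .
\end{align}
The terms with an empty word are covered by Lem.~\ref{kuz}. Let $|\alpha|=i\ge1$ and $|\beta|=m\ge1$. By (\ref{stages}) and (\ref{major}), $|K(\alpha\mid\beta)|$ is at most the integral of $\mathcal{M}(A,w_mBw_m)$ over the adelic orbits of $\alpha$ and $\beta$. Folding up, the sum of these terms is at most
\begin{align*}
\iint_{[N_i]^2}\iint_{[N_m]^2}\ \sum_{A\in M_i(F)}\ \sum_{B\in M_m(F)}\mathcal{M}\big(u^tAv,\,w_mu'^tBv'w_m\big)\,du'\,dv'\,du\,dv .
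\end{align*}
This is finite, since $\mathcal{M}$ is rapidly decreasing and the domain is compact.

\subsection{Step 6: Poisson and cancellation}
Let $|\alpha|+|\beta|=n-1$ and $f=\sR_\beta\sL_\alpha\Phi$. For $c\in F^\times$ we have $f^\vee(c)=\sR_{[c]_1}f=K(\alpha\mid\beta[c]_1)$. By Lem.~\ref{commute}, also $f(c)=\sL_{[c]_1}f=K(\alpha[c]_1\mid\beta)$. If $\beta=\beta'[b]_m$, then Lem.~\ref{zero} and Lem.~\ref{commute} give
\begin{align*}
f(0) \ = \ \sL_{[1/b]_{m+1}}\sR_{\beta'}\sL_\alpha\Phi \ = \ K(\alpha[1/b]_{m+1}\mid\beta').
\end{align*}
If $\alpha=\alpha'[a]_l$, then $f=\sL_{[a]_l}\phi$ with $\phi:=\sR_\beta\sL_{\alpha'}\Phi$, and so $f^\vee=\overline{\sR}_{[a]_l}\phi^\vee$. Lem.~\ref{zero} for $\overline\psi$ gives
\begin{align*}
f^\vee(0) \ = \ \overline{\sL}_{[1/a]_{l+1}}\phi^\vee \ = \ K(\alpha'\mid\beta[1/a]_{l+1}).
\end{align*}
The cases of an empty word are immediate. This proves (\ref{termwise}).

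Now add the Poisson formulae for all $f_{\alpha,\beta}$. Consider a mixed integral $K(\alpha[c]_r\mid\beta)$ whose first word is non-empty. If $r=1$, it occurs on the left side as $f_{\alpha,\beta}(c)$. If $r\ge2$, it occurs as $f_{\alpha,\,\beta[1/c]_{r-1}}(0)$. This accounts exactly once for every term on the left, apart from the values $f_{\alpha,\varnothing}(0)$. The right side is symmetric. By (\ref{absconv}) and Lem.~\ref{kuz} both sides converge absolutely, and we obtain
\begin{align*}
\sum_{\substack{|\alpha|+|\beta|=n\\ \alpha\ne\varnothing}}K(\alpha\mid\beta)+\sum_{|\alpha|=n-1}\sL_\alpha\Phi(0)
\ = \sum_{\substack{|\alpha|+|\beta|=n\\ \beta\ne\varnothing}}K(\alpha\mid\beta)+\sum_{|\beta|=n-1}\overline{\sL}_\beta\Phi^\vee(0).
\end{align*}
Cancelling the common terms leaves (\ref{PSF}). Thm.~\ref{sumthm} is proved.

\section{Proof of Theorem \ref{FEthm}}

Let $n\ge2$, $G:=\GL_n$ and $N:=N_n$. Embed $\R_{>0}$ diagonally at the archimedean places, in such a way that $|t|=t$. Then $G(\A)=\R_{>0}\times G^1$, where $G^1$ is defined by $|\det g|=1$. We regard functions on $[G]:=G(F)\backslash G^1$ as functions on $G(F)\backslash G(\A)$ which are invariant under $\R_{>0}$. For a continuous function $h$ on $[G]$, put $W_h(g):=\int_{[N]}h(vg)\theta(v)\,dv$.

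\subsection{Whittaker coefficients}
Let $\mathcal P\subset G$ be the mirabolic subgroup. For $0\le k\le n-1$, let $V_k\subset N$ consist of the matrices whose upper left block of size $n-k$ is the identity. For $k\ge1$, put $\theta_k(v):=\theta(v)\psi(-v_{n-k,n-k+1})$. The next lemma is the usual argument for the Fourier expansion, due to Piatetski-Shapiro and Shalika \cite{Sha}.

\begin{lemma}\label{fourier}
Let $h$ be continuous on $[G]$ with $W_h=0$, and let $\mathcal G\supset\mathcal P(\A)$ be a subgroup of $G(\A)$. Suppose that
\begin{align}\label{degen}
\int_{[V_k]}h(vg)\,\theta_k(v)\,dv=0\qquad(g\in\mathcal G,\ 1\le k\le n-1).
\end{align}
Then $h=0$ on $\mathcal G$. In particular, a cuspidal $h$ with $W_h=0$ is zero.
\end{lemma}

\begin{proof}
Put $h_k(g):=\int_{[V_k]}h(vg)\theta(v)\,dv$, so that $h_0=h$ and $h_{n-1}=W_h$. Suppose $h_k=0$ on $\mathcal G$, and let $g\in\mathcal G$. Let $u$ run over the subgroup of $N$ given by column $n-k+1$. Then $u\mapsto h_{k-1}(ug)$ is a continuous function on $(\A/F)^{n-k}$. Its constant Fourier coefficient is (\ref{degen}). The others have the form $h_k(\gamma g)$ with $\gamma\in\GL_{n-k}(F)\subset\mathcal G$. So $h_{k-1}=0$ on $\mathcal G$, and we descend to $k=0$. A cuspidal $h$ satisfies (\ref{degen}) on all of $G(\A)$, since $\theta_k$ is trivial on the unipotent radical of type $(n-k,k)$.
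\end{proof}

Fix a finite place $\fp$. We quote a result of Bernstein and Zelevinsky \cite[3.2, 3.5]{BZ2}. If a smooth representation of $\mathcal P(F_\fp)$ has a non-zero $(N(F_\fp),\overline\theta)$-equivariant functional, then it contains a non-zero subrepresentation which has no non-zero $(V_k(F_\fp),\overline{\theta_k})$-equivariant functional for any $1\le k\le n-1$.

\begin{lemma}\label{isolate}
Let $h$ be a continuous function of moderate growth on $[G]$, right invariant under a compact open subgroup of the finite adelic points of $G$. If $W_h=0$, then $\int_{[G]}h\varphi=0$ for every cusp form $\varphi\in\pi$.
\end{lemma}

\begin{proof}
The functions $h$ satisfying these hypotheses form a smooth representation $\mathcal V$ of $G(F_\fp)$. Suppose that $\mathcal V$ pairs non-trivially with $\pi$. Then $\mathcal V$ maps onto $\widetilde\pi_\fp$. This is a local component of a cuspidal representation, so it has a Whittaker functional by Lem.~\ref{fourier}. Hence $\mathcal V$ has one too. Let $\tau\subset\mathcal V$ be the subrepresentation provided by the quoted result, and let $0\ne h\in\tau$.

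Let $\A^\fp$ be the adeles away from $\fp$. For $g\in G(\A^\fp)$, the integral in (\ref{degen}) defines a $(V_k(F_\fp),\overline{\theta_k})$-equivariant functional on $\tau$, so it vanishes. As $\tau$ is stable under $\mathcal P(F_\fp)$, (\ref{degen}) holds with $\mathcal G=\mathcal P(F_\fp)G(\A^\fp)$. By Lem.~\ref{fourier}, $h$ vanishes on $G(F)G(\A^\fp)$. This set is dense in $G(\A)$, so $h=0$, a contradiction.
\end{proof}

\subsection{Isolating a single representation}
For a rapidly decreasing function $\Phi_1$ and $\sigma>n$, the integral $\int_{G(\A)}|\Phi_1(g)||\det g|^\sigma dg$ converges, by comparison with $\prod_{j=0}^{n-1}\zeta_F(\sigma-j)$. Taking $\Phi_1(g)=\sup_{1\le r\le2}|\Phi(g/r)|$, we deduce that
\begin{align}\label{L1}
\int_{G^1}|\Phi(tg)|\,dg \ \ll_{\sigma,\Phi} \ t^{-n\sigma}\qquad(t>0,\ \sigma>n).
\end{align}

\begin{prop}[Voronoi formula]\label{voronoi}
For every cusp form $\varphi\in\pi$ and every $x\in G^1$,
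\begin{align}\label{vor}
\int_{G^1}\Phi(g)\,\varphi(xg)\,dg \ = \ \int_{G^1}\widehat\Phi(g)\,\varphi(xg^{-1})\,dg .
\end{align}
\end{prop}

\begin{proof}
For $x,y\in G^1$, put
\begin{align*}
\mathcal{H}(x,y):=\sum_{\substack{\gamma\in M_n(F)\\ \rank\gamma\ge n-1}}\Big(\Phi(x^{-1}\gamma y)-\widehat\Phi(y^{-1}\gamma x)\Big).
\end{align*}
The sum of the absolute values of the individual terms has moderate growth. The Fourier transform of $\Phi(x^{-1}\,\cdot\,y)$ is $\widehat\Phi(y^{-1}\,\cdot\,x)$. So Thm.~\ref{sumthm} and Lem.~\ref{kuz} give
\begin{align*}
\iint_{[N]^2}\mathcal{H}(u^{-t}x,vy)\,\theta(uv)\,du\,dv \ = \ 0\qquad(x,y\in G^1).
\end{align*}
Put $h(x):=\int_{[G]}\mathcal{H}(x,y)\varphi(y)\,dy$. Applying Lem.~\ref{isolate} in the variable $y$, we find that $\int_{[N]}h(u^{-t}x)\theta(u)\,du=0$ for all $x$.

The matrices of rank $n-1$ do not contribute to $h$. To see this, group the terms $\Phi(x^{-1}\gamma y)$ by the kernel of $\gamma$. The group $G(F)$ permutes these lines transitively. The sum over the $\gamma$ with a fixed kernel is left invariant in $y$ under the adelic unipotent radical of the stabilizer of this line. After unfolding, which the rapid decay of $\varphi$ permits, we meet a constant term of $\varphi$, and this is zero. The terms $\widehat\Phi(y^{-1}\gamma x)$ are grouped by the image of $\gamma$ and treated in the same way.

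Unfolding the invertible terms, we see that $h(x)$ is the difference of the two sides of (\ref{vor}). By (\ref{L1}), it is continuous and cuspidal. Lem.~\ref{fourier}, applied to $x\mapsto h(x^{-t})$, gives $h=0$.
\end{proof}

\subsection{Mellin transform}\label{mellin}
Let $\xi(g)=\langle\pi(g)\varphi,\varphi'\rangle$ be a matrix coefficient of $\pi$. Then $\widetilde\xi(g):=\xi(g^{-1})$ is one of $\widetilde\pi$. For large $\re s$, put
\begin{align*}
Z(s,\Phi,\xi):=\int_{G(\A)}\Phi(g)\xi(g)|\det g|^{s+\frac{n-1}2}dg=\int_0^\infty t^{n(s+\frac{n-1}2)}\bigg(\int_{G^1}\Phi(tg)\xi(g)\,dg\bigg)\frac{dt}t .
\end{align*}
By Prop.~\ref{voronoi}, the inner integral equals $t^{-n^2}\int_{G^1}\widehat\Phi(g/t)\widetilde\xi(g)\,dg$. By (\ref{L1}) it therefore decays rapidly both at $0$ and at $\infty$. So $Z(s,\Phi,\xi)$ is entire and bounded in vertical strips, and the substitution $t\mapsto1/t$ gives
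\begin{align}\label{ZFE}
Z(s,\Phi,\xi) \ = \ Z(1-s,\widehat\Phi,\widetilde\xi).
\end{align}

Take factorizable data. Outside $S$, let the vectors be spherical and let $\Phi_\nu$ be the characteristic function of the integral matrices, which is self-dual. By the definition of $\lambda_\pi(\fm)$,
\begin{align*}
Z(s,\Phi,\xi) \ = \ L^S(s,\pi)\prod_{\nu\in S}Z_\nu(s,\Phi_\nu,\xi_\nu),
\end{align*}
where $Z_\nu$ is the corresponding local integral. The right side of (\ref{ZFE}) factors likewise. We recall the local theory from \cite[Thm.~3.3, 8.7]{GJ} and \cite{Jac0}. The $Z_\nu$ continue meromorphically and satisfy
\begin{align*}
Z_\nu(1-s,\widehat\Phi_\nu,\widetilde\xi_\nu) \ = \ \gamma(s,\pi_\nu,\psi_\nu)\,Z_\nu(s,\Phi_\nu,\xi_\nu).
\end{align*}
The factor $L(s,\pi_\nu)$ has no zeros and is a finite sum of integrals $Z_\nu$. Hence the completed $L$-function is a finite sum of functions $Z(s,\Phi,\xi)$. It is therefore entire and bounded in vertical strips, and $L^S(s,\pi)$ is entire. Finally, (\ref{FE}) follows from (\ref{ZFE}). Thm.~\ref{FEthm} is proved.

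\subsection{The case of holomorphic newforms}\label{classical}
Let $F=\Q$ and $\psi_\infty(x)=e^{2\pi ix}$. Let $\pi$ come from a newform $f$ of weight $k\ge1$, level $q$ and nebentypus $\chi$, with normalized coefficients $a_f(m)$. We insert the standard local factors \cite[\S3, \S5]{JL}. With $\Lambda(s,f):=(2\pi)^{-s}\Gamma(s+\frac{k-1}2)\sum_m a_f(m)m^{-s}$, equation (\ref{FE}) becomes
\begin{align*}
\Lambda(s,f) \ = \ i^k\,\epsilon_f\,q^{\frac12-s}\,\overline{\Lambda(1-\overline s,f)},\qquad \epsilon_f:=\prod_{p\mid q}\epsilon(\tfrac12,\pi_p,\psi_p).
\end{align*}

Suppose $\chi$ is primitive, and let $\omega$ be the central character of $\pi$. For $p^e\,\|\,q$, the representation $\pi_p$ is induced from $(\rho,\omega_p\rho^{-1})$, where $\rho$ is unitary and unramified with $\rho(p)=a_f(p)$. Its root number is $\overline{a_f(p)}^{\,e}\epsilon(\frac12,\omega_p,\psi_p)$. Hence $\epsilon_f=\chi(-1)\epsilon_\chi\overline{a_f(q)}$, where $\epsilon_\chi$ is the normalized Gauss sum.

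Suppose $\chi$ is trivial and $q$ is square-free. For $p\mid q$, the representation $\pi_p$ is an unramified twist of the Steinberg representation, with root number $-\sqrt p\,a_f(p)$. Hence $\epsilon_f=\mu(q)\sqrt q\,a_f(q)$. These are the root numbers in \cite[Thm.~1.3, 1.4]{KL}.

\section{The converse (Theorem \ref{convthm})}

Let $\mathcal W_n$ be the space of Kloosterman distributions $T$ such that $\Delta_1,\dots,\Delta_n$ are rational on $T$ and $\Delta_n$ is rational on $T'$. The moduli are constant along orbits, so $\Ku_\psi\in\mathcal W_n$ by Thm.~\ref{sumthm}. We must show that $\Ku_\psi$ spans $\mathcal W_n$.

\subsection{The moduli as operators}
For a function $\eta$ on $\A$, we write $\eta(\Delta_i)$ for the operator of multiplication by $\eta\circ\Delta_i$. We define $\eta(\Delta_j^*)$ by $(\eta(\Delta^*_j)\Phi)^\vee=\eta(\Delta_j)\Phi^\vee$. This is a Fourier multiplier in the entries of the lower right $j\times j$ block. If $i+j\le n$, then after a Fourier transform in that block both $\Delta_i$ and $\Delta_j^*$ are multiplications by polynomials. So functions of the pair $(\Delta_i,\Delta^*_j)$ make sense. We use the word ``rational'' for these operators as well. Thus $\Delta_n^*$ is rational on every $T\in\mathcal W_n$.

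\begin{lemma}\label{commutator}
Let $i,j\ge1$ with $i+j=n+1$, and let $t\in\A$. If $\eta$ is a character of $\A$ or lies in $C_c^\infty(\A)$, then
\begin{align*}
\psi(t\Delta_j^*)\,\eta(\Delta_i)\,\psi(-t\Delta_j^*) \ = \ \eta\big(\Delta_i-t\,\Delta_{i-1}\Delta^*_{j-1}\big).
\end{align*}
\end{lemma}

\begin{proof}
The two blocks have only the entry $x_{i,i}$ in common. Take the Fourier transform in all other entries of the lower right block. Then $\psi(t\Delta_j^*)$ is the substitution $x_{i,i}\mapsto x_{i,i}-t\Delta^*_{j-1}$, followed by multiplication by a function of modulus one which does not involve $x_{i,i}$. Also, $\Delta_i$ is an affine function of $x_{i,i}$ with slope $\Delta_{i-1}$.
\end{proof}

\begin{lemma}\label{cutoff}
Let $Q$ be $\Delta_i$, or a pair $(\Delta_i,\Delta_j^*)$ with $i+j\le n$, and let $r=1$ or $2$ accordingly. Suppose the components of $Q$ are rational on $T$. Then $T\circ\eta(Q)=0$ for every $\eta\in C_c^\infty(\A^r)$ which vanishes on $F^r$.
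\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $\eta$ has small support. Then $\eta=\eta'\eta^{\mathrm{per}}$, where $\eta^{\mathrm{per}}$ is the $F^r$-periodization of $\eta$ and $\eta'\in C_c^\infty(\A^r)$. The Fourier coefficients of $\eta^{\mathrm{per}}$ are supported on a lattice and decay rapidly. So we may apply $T$ term by term, and we get $T\circ\eta(Q)=\eta^{\mathrm{per}}(0)\,T\circ\eta'(Q)=0$.
\end{proof}

For each $a\in F$, fix $\eta_a\in C_c^\infty(\A)$ with $\eta_a(a)=1$ which vanishes on the rest of $F$.

\subsection{An uncertainty principle}
Fix a finite place $\fp$. Kloosterman distributions on $M_n(F_\fp)$ and their duals are defined as over $\A$. Let $Q=\Delta_i\Delta_j^*$ with $i,j\ge0$ and $i+j\le n$. We say that $Q$ \emph{vanishes on} a distribution $U$ if $U\circ\eta(Q)=0$ for all $\eta\in C_c^\infty(F_\fp^\times)$. This says that a partial Fourier transform of $U$ is supported on $Q=0$. Equivalently, $U$ is invariant under $\psi(tQ)$ for all $t\in F_\fp$. Passing to the dual interchanges $\Delta_i$ and $\Delta_i^*$.

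Part (\ref{uncb}) of the next lemma is a variant of a lemma of Jacquet (see \cite{Jac1} and \cite[Sect.~1]{AG}), in which all of $\Delta_1^*,\dots,\Delta_{n-1}^*$ are assumed to vanish.

\begin{lemma}\label{uncertain}
A Kloosterman distribution $U$ on $M_n(F_\fp)$ is zero in each of the following cases:
\begin{enumerate}
\item\label{unca} $\Delta_{n-1}$ and $\Delta_n$ vanish on $U$;
\item\label{uncb} $\Delta_1,\dots,\Delta_{n-1}$ and $\Delta^*_{n-1}$ vanish on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=1$ this is trivial, as $\Delta_0=\Delta_0^*=1$. Let $n\ge2$. By \cite[6.9, 6.15]{BZ1}, a locally closed invariant set without relevant orbits carries no non-zero equivariant distribution. With Lem.~\ref{relevant}, this proves (\ref{unca}).

In (\ref{uncb}), $U$ is a distribution on $\mathcal X:=\{\Delta_1=\dots=\Delta_{n-1}=0\}$. The relevant orbits in $\mathcal X$ make up $\mathcal Z:=\{zw_nv: z\in F_\fp^\times,\ v\in N_n(F_\fp)\}$. The sets $\mathcal X\setminus\overline{\mathcal Z}$ and $\overline{\mathcal Z}\setminus\mathcal Z$ contain no relevant orbit, and twisted coinvariants for a $p$-adic unipotent group form an exact functor. So $C_c^\infty(\mathcal X)$, $C_c^\infty(\overline{\mathcal Z})$ and $C_c^\infty(\mathcal Z)$ have the same twisted coinvariants. It follows that
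\begin{align*}
\Omega_\Phi(z) \ := \ \int_{N_n(F_\fp)}\Phi(zw_nv)\,\theta(v)\,dv
\end{align*}
has compact support in $F_\fp^\times$, and that $U(\Phi)$ depends only on $\Omega_\Phi$.

The computations of Step 1 and Lem.~\ref{zero} are valid over $F_\fp$, except that the Jacobians now contribute a power of $|z|$. Up to this power, they show that $\Omega_\Phi(z)$ equals
\begin{align*}
\int_{F_\fp}\overline{\sL}_{[1/z]_{n-1}}\Phi^\vee(y)\,dy .
\end{align*}
This involves $\Phi^\vee$ only on the set where $\Delta_{n-1}=\det(w_{n-1}/z)$. Choose $\eta\in C_c^\infty(F_\fp^\times)$ equal to $1$ at these values for all $z$ in the support of $\Omega_\Phi$. Then $\Omega_\Phi$ does not change when $\Phi$ is replaced by $\eta(\Delta^*_{n-1})\Phi$. Hence $U(\Phi)=U(\eta(\Delta^*_{n-1})\Phi)=0$.
\end{proof}

\subsection{Descent}
Let $U$ be a Kloosterman distribution on $M_n(F_\fp)$, and let $1\le m<n$. Let $\rho(A,X,Y)$ be a locally constant function of compact support, where $A\in\GL_m(F_\fp)$. For $\phi\in C_c^\infty(M_{n-m}(F_\fp))$, define $g_{\rho,\phi}$ to be $\rho(A,X,Y)\phi(D)$ at $\bfm(A,D;X,Y)$, and zero where $\Delta_m=0$. Put $U_\rho(\phi):=U(g_{\rho,\phi})$.

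\begin{lemma}\label{descent}
Each $U_\rho$ is a Kloosterman distribution on $M_{n-m}(F_\fp)$. If all $U_\rho$ are zero, then $\Delta_m$ vanishes on $U$. Moreover, for $0\le j\le n-m$:
\begin{enumerate}
\item if $\Delta_{m+j}$ vanishes on $U$, then $\Delta_j$ vanishes on $U_\rho$;
\item if $\Delta_j^*$ or $\Delta_m\Delta_j^*$ vanishes on $U$, then $\Delta_j^*$ vanishes on $U_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By ($*$), $U_\rho$ depends only on the function $A\mapsto\iint\rho(A,X,Y)\psi(X_{m,1}+Y_{1,m})\,dX\,dY$. A pair $(u,v)\in N_{n-m}^2$ acts by $(D,X,Y)\mapsto(u^tDv,Xv,u^tY)$. This preserves $X_{m,1}$ and $Y_{1,m}$, so $U_\rho$ is equivariant. The $g_{\rho,\phi}$ span the test functions on $\{\Delta_m\ne0\}$, which gives the second assertion. Part (1) follows from $\Delta_{m+j}(\bfm(A,D;X,Y))=\det A\cdot\Delta_j(D)$. For (2), note that $\eta(\Delta_j^*)$ acts only on the lower right block and commutes with its translations. Hence $\eta(\Delta_j^*)g_{\rho,\phi}=g_{\rho,\,\eta(\Delta^*_j)\phi}$. For $\eta\in C_c^\infty(F_\fp^\times)$, the partial Fourier transform of this function is supported where $\Delta_m\Delta_j^*\ne0$, so $U$ annihilates it.
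\end{proof}

A distribution $T$ on $M_n(\A)$ gives distributions $\Phi_\fp\mapsto T(\Phi_\fp\otimes\Phi^\fp)$ on $M_n(F_\fp)$, one for each test function $\Phi^\fp$ away from $\fp$. We say that $Q$ vanishes on $T$ \emph{at $\fp$} if it vanishes on all of these.

\begin{prop}\label{zigzag}
Let $n\ge2$ and $T\in\mathcal W_n$. If $\Delta^*_{n-1}$ vanishes on $T$ at $\fp$, then $T=0$.
\end{prop}

\begin{proof}
We show by induction on $m$ that $\Delta_m$ vanishes on $T$ at $\fp$ for $1\le m\le n-1$. Assume this for $\Delta_1,\dots,\Delta_{m-1}$, and let $U$ be any of the local distributions attached to $T$.

First apply Lem.~\ref{descent} to the dual $U'$, with $n-m$ in place of $m$. We get distributions on $M_m(F_\fp)$ on which $\Delta_{m-1}$ and $\Delta_1^*,\dots,\Delta^*_{m-1}$ vanish. They are zero, by Lem.~\ref{uncertain}.(\ref{uncb}) applied to their duals. So $\Delta^*_{n-m}$ vanishes on $T$ at $\fp$.

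Thus $T$ is invariant under $\psi(t\Delta^*_{n-m})$ for $t\in F_\fp$. It is also invariant under $\psi(\Delta_{m+1})$. By Lem.~\ref{commutator}, it is invariant under $\psi(t\Delta_m\Delta^*_{n-m-1})$ for $t\in F_\fp$. In other words, $\Delta_m\Delta^*_{n-m-1}$ vanishes on $T$ at $\fp$.

Now apply Lem.~\ref{descent} to $U$ itself. Both $\Delta^*_{n-m}$ and $\Delta^*_{n-m-1}$ vanish on each $U_\rho$. So $U_\rho=0$, by Lem.~\ref{uncertain}.(\ref{unca}) applied to its dual. Hence $\Delta_m$ vanishes on $U$, which completes the induction.

Finally, Lem.~\ref{uncertain}.(\ref{uncb}) shows that every $U$ is zero.
\end{proof}

\subsection{End of the proof}
Let $n\ge2$ and $T\in\mathcal W_n$. Since $\Delta_1$ and $\Delta_n^*$ are rational on $T$, Lem.~\ref{commutator} with $i=1$ shows that $\Delta^*_{n-1}$ is rational on $T$. Put $T_1:=T\circ\eta_1(\Delta_1)$.

We claim that $T_1=0$ implies $T=0$. Indeed, if $T_1=0$, then conjugation by $\psi(c\Delta_n^*)$ gives
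\begin{align*}
T\circ\eta_1(\Delta_1-c\Delta^*_{n-1}) \ = \ 0\qquad(c\in F).
\end{align*}
Let $a\in F$ and $d\in F^\times$, and take $c=(a-1)/d$. Composing with $\eta_a(\Delta_1)\eta_d(\Delta^*_{n-1})$ and using Lem.~\ref{cutoff}, we get $T\circ\eta_a(\Delta_1)\eta_d(\Delta^*_{n-1})=0$. By Lem.~\ref{cutoff} again, $T\circ\eta(\Delta_1,\Delta^*_{n-1})=0$ for every $\eta\in C_c^\infty(\A^2)$ which vanishes on $F\times\{0\}$. The test functions whose Fourier transform in the lower right block of size $n-1$ has compact support are dense. It follows that $\Delta^*_{n-1}$ vanishes on $T$ at $\fp$, and Prop.~\ref{zigzag} proves the claim.

By Lem.~\ref{cutoff}, $T_1$ is invariant under multiplication by $\psi(t(x_{1,1}-1))$ for every $t\in\A$. By ($*$), applied after a Fourier transform in $x_{1,1}$, it factors through restriction to the hyperplane $x_{1,1}=1$. On this hyperplane we use the coordinates $\bfm(1,D;X,Y)$ and apply ($*$) to $(X,Y)$. We find that
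\begin{align*}
T_1 \ = \ T^\flat\circ\sL_{[1]_1}
\end{align*}
for a tempered distribution $T^\flat$ on $M_{n-1}(\A)$. It is unique, since $\sL_{[1]_1}$ is surjective.

The map $\sL_{[1]_1}$ intertwines the actions of the lower right $N_{n-1}\times N_{n-1}$. It carries $\psi(c\Delta_{j+1})$ to $\psi(c\Delta_j)$, and $\psi(c\Delta^*_{n-1})$ to $\psi(c\Delta^*_{n-1})$. All these operators commute with $\eta_1(\Delta_1)$. Hence $T^\flat\in\mathcal W_{n-1}$. By the claim, $T\mapsto T^\flat$ is injective, so $\dim\mathcal W_n\le\dim\mathcal W_{n-1}$.

If $T\in\mathcal W_1$, then $T=\sum_{a\in F}c_a\delta_a$ by Lem.~\ref{cutoff}. The rationality of $\Delta_1^*$ says that $T$ is invariant under translation by $F$, so $c_a$ is constant. Therefore $\dim\mathcal W_n\le1$ for every $n$.

It remains to note that $\Ku_\psi\ne0$. The only relevant orbit with all moduli equal to $1$ is that of the identity matrix. So $\Ku_\psi\circ\prod_i\eta_1(\Delta_i)$ is the composite of $n$ surjective maps $\sL_{[1]_1}$, and it is non-zero. Thm.~\ref{convthm} is proved.

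\begin{thebibliography}{99}

\bibitem{AG} A. Aizenbud and D. Gourevitch, \emph{Smooth transfer of Kloosterman integrals (the Archimedean case)}, Amer. J. Math. \textbf{135} (2013), 143--182.

\bibitem{BZ1} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no. 3, 1--68.

\bibitem{BZ2} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 441--472.

\bibitem{BL} V. Blomer and W. H. Leung, \emph{A $\GL(3)$ converse theorem via a ``beyond endoscopy'' approach}, arXiv:2401.04037.

\bibitem{BFL} A. R. Booker, M. Farmer and M. Lee, \emph{An extension of Venkatesh's converse theorem to the Selberg class}, arXiv:2207.00451.

\bibitem{DW} T. Deng and D. Wu, \emph{A trace formula derivation of the functional equation for symmetric square $L$-functions}, arXiv:2606.15729.

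\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.

\bibitem{Her} P. E. Herman, \emph{The functional equation and beyond endoscopy}, Pacific J. Math. \textbf{260} (2012), 497--513.

\bibitem{Jac0} H. Jacquet, \emph{Principal $L$-functions of the linear group}, Proc. Sympos. Pure Math. \textbf{33}, Part 2, Amer. Math. Soc., 1979, 63--86.

\bibitem{Jac1} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. \textbf{120} (2003), 121--152.

\bibitem{Jac2} H. Jacquet, \emph{Facteurs de transfert pour les int\'egrales de Kloosterman}, C. R. Math. Acad. Sci. Paris \textbf{336} (2003), 121--124.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem{KL} C.-H. Kwan and W. H. Leung, \emph{Trace formula and functional equation}, arXiv:2410.16921.

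\bibitem{KL2} C.-H. Kwan and W. H. Leung, \emph{Character sum, reciprocity and Voronoi formula}, arXiv:2410.11193.

\bibitem{Lan} R. P. Langlands, \emph{Beyond endoscopy}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004, 611--697.

\bibitem{Li} Z. Li, \emph{Beyond endoscopy: Poisson summation formula and Kuznetsov trace formula on $\GL_2$}, arXiv:2410.15627.

\bibitem{Sak1} Y. Sakellaridis, \emph{Relative functoriality and functional equations via trace formulas}, arXiv:1801.03881.

\bibitem{Sak2} Y. Sakellaridis, \emph{Local and global questions ``beyond endoscopy''}, arXiv:2310.02438.

\bibitem{Sha} J. A. Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. (2) \textbf{100} (1974), 171--193.

\bibitem{Ven} A. Venkatesh, \emph{Limiting forms of the trace formula}, Ph.D. thesis, Princeton University, 2002.

\end{thebibliography}

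\end{document}
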